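# Linearizable billiards in Euclidean and pseudo-Euclidean spaces and Treschev's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Treschev's conjecture: there are real-analytic billiards whose dynamics near a 2-periodic trajectory is analytically conjugate to a rigid rotation. The result holds in every dimension and signature, for all multipliers satisfying the Bruno condition. It follows from a theorem that assumes no symmetry of the table: a periodic trajectory with Bruno multipliers and an orthogonal reflection can be made analytically linearizable by reshaping a single non-degenerate mirror. We also prove that tables with a periodic disc on which the return map is conjugate to a rotation are $C^\infty$-dense among strictly convex tables in the Euclidean plane.

MSC2020 numbers: 37C83, 37J35, 37J40, 70H06, 45E10

## 1. Introduction

The phase space of a billiard within a quadric is filled with invariant tori, in Euclidean and in pseudo-Euclidean spaces [KT2009, DR2012]. Their frequencies vary with the caustics, and the periodic tori are described by Cayley-type conditions and extremal polynomials [DR2019, ADR2019]. A central question is to what extent integrability is confined to quadrics. In the Euclidean plane, ellipses are singled out by polynomial integrals [BM2017, Glu2021] and by suitable families of convex caustics [KS2018, BM2022]. A recent preprint [OAI2026] treats an arbitrarily thin foliated neighbourhood of the boundary.

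Treschev proposed that the answer is different away from the boundary. He found a formal power series describing a symmetric table whose billiard map is conjugate to a rotation near a 2-periodic trajectory. On numerical evidence, he conjectured that it converges for good rotation angles [Tre2013, Tre2015, ST2019]. He obtained a formal solution and similar evidence in higher dimensions [Tre2017]; see also the surveys [BMMT2018, BM2025]. The closest results known to us concern the plane. Wang and Zhang [WZ2022] proved by a KAM-type iteration that the series is of Gevrey class for Diophantine angles. Koval [Kov2025] proved generic divergence when the normal form and the odd Taylor coefficients of the table are prescribed as parameters.

Our aim is to prove convergence in all dimensions. In fact we show that only one mirror needs to be adjusted, while the others may be arbitrary analytic hypersurfaces. This gives billiards that are Liouville integrable on an open invariant set and whose mirrors are not quadrics.

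The sections are arranged as follows. Section 2 describes the return map of a periodic trajectory. In Section 3, we state the main result, Theorem 3.1, and reduce it to one scalar equation. Section 4 contains the main new step: an averaging operator of Abel type is inverted with no loss in the domain of analyticity. In Section 5, we complete the proof by the order-doubling method of Rüssmann and Bruno [Rüs1967, Bru1971]. Treschev's conjecture is deduced in Section 6, which also contains examples. In Section 7, we prove the density theorem for smooth convex tables.

The proof of Theorem 3.1 is carried out over $\mathbf C$. It therefore covers elliptic trajectories as well as hyperbolic ones, such as the axes of an ellipse in the Minkowski plane.

## 2. Billiards and return maps

**Pseudo-Euclidean billiards.** Consider $\mathbf R^{n+1}$, $n\ge1$, with a non-degenerate scalar product of any signature. Billiard reflection preserves the tangential component of the velocity and reverses the normal one. It is defined when the normal is not light-like.

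We consider periodic trajectories which are not light-like and whose reflections are all defined and transversal. Changing the sign of the scalar product if necessary, we assume that the velocity has scalar square $1$. Oriented lines of this type form a symplectic manifold. Reflections are symplectic, and reversal of orientation is antisymplectic [KT2009].

**The distinguished mirror.** Let $O$ be a reflection point which the trajectory meets once per period. We assume that either the reflection at $O$ is orthogonal or the space is Euclidean. Then there are coordinates $(x_0,x)\in\mathbf R\times\mathbf R^n$ centred at $O$, with scalar square $x_0^2+\sum\nu_jx_j^2$, $\nu_j=\pm1$, in which the table is locally
$$x_0<f(x),\qquad f(0)=0,\quad \nabla f(0)=0.$$
The mirror is *non-degenerate* if $\det f''(0)\ne0$, which we always assume. We describe it by the Legendre transform
$$g(\xi)=f(x)+\xi\cdot x,\qquad \xi=-\nabla f(x),$$
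where the dot is the standard bilinear pairing. The germs $f$ and $g$ determine each other, and so do their jets of any order at least $2$.

**Reflection.** A line along which $x_0$ increases has momentum $(\gamma(p),p)$, where $\gamma(p)=(1-\sum\nu_jp_j^2)^{1/2}$. Its equation is $x=q-x_0\nabla\gamma(p)$. The symplectic form is $\omega=d(q\cdot dp)$.

Let $M_g$ send an incoming line $(q,p)$ to the reflected line with reversed orientation, $(q',p')$. Put
$$W=\gamma(p)+\gamma(p'),\qquad \xi=\frac{p+p'}{W},\qquad S(p,p')=W\,g(\xi).\tag{2.1}$$
The reflection law says that the sum of the two momenta is conormal to the mirror. This means that $\xi=-\nabla f(x)$ at the impact point. Thus $S$ is the critical value in $x$ of $Wf(x)+(p+p')\cdot x$. Differentiating it shows that $M_g$ is given by
$$q=\partial_pS,\qquad q'=\partial_{p'}S.\tag{2.2}$$
This is a version of the support-function generating function of [BM2017].

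**The return map.** Given $(q',p')$, reverse this line and follow it through the remaining reflections of the period. Denote by $J(q',p')$ the resulting line, which again approaches the distinguished mirror. The map $J$ is antisymplectic and does not depend on $g$. The return map is
$$T=J\circ M_g .$$
On the periodic trajectory, $q=q'=0$ and $p+p'=0$. We measure $p$ and $p'$ from their values there, so that all three maps fix $0$. Denote $\Lambda=DT(0)$. Its eigenvalues $\lambda_1^{\pm1},\dots,\lambda_n^{\pm1}$ are the *multipliers*.

**Definition 2.1.** The multipliers satisfy the *Bruno condition* if $\lambda^k\neq1$ for all $k\in\mathbf Z^n\setminus\{0\}$ and
$$\sum_{j\ge0}2^{-j}\log\Omega(2^j)<\infty,\qquad \Omega(N)=1+\max_{0<|k|\le N}|1-\lambda^k|^{-1}.$$
Here $|k|=\sum|k_j|$.

The condition holds for all Diophantine multipliers, and hence for almost every $\lambda$ in the unit torus. For $n=1$, it also holds whenever $|\lambda|\ne1$.

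We write $O_N$ for a germ whose Taylor series has no terms of degree less than $N$.

## 3. Linearizable periodic trajectories

**Theorem 3.1.** *Consider a periodic trajectory with Bruno multipliers in a table whose boundary is real-analytic near the reflection points. Suppose that it meets a point $O$ once per period, and is reflected there orthogonally off a non-degenerate mirror $x_0=f(x)$.*

*Then there is a real-analytic germ $\tilde f=f+O_4$ with the following property. If the mirror at $O$ is replaced by $x_0=\tilde f(x)$ and all other mirrors are kept, then the return map is conjugate to $\Lambda$ near its fixed point by a real-analytic symplectic map.*

Both reflections of a 2-periodic trajectory are orthogonal. The theorem is proved in Section 5; here we prepare the proof.

**Normal coordinates.** Under the assumptions of the theorem, $W(0)=2$, and time reversal shows that $M_g$ and $J$ are involutions. Denote their linear parts by $\sigma$ and $\tau$. Then
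$$\Lambda=\tau\sigma,\qquad \sigma(q,p)=(q,-p-2f''(0)q).\tag{3.1}$$
The $2n$ multipliers are distinct. If $v_j$ is an eigenvector for $\lambda_j$, then $\sigma v_j$ is one for $\lambda_j^{-1}$. Write points of $\mathbf C^{2n}$ as $\sum(z_jv_j+w_j\sigma v_j)$, and put $z=u+iy$, $w=u-iy$. Then
$$\Lambda(z,w)=(\lambda_jz_j,\lambda_j^{-1}w_j)_j,\qquad \sigma(u,y)=(u,-y).$$

**Corollary 3.2.** *Suppose in addition that all $|\lambda_j|=1$. Then the new return map has $n$ independent commuting analytic integrals on an invariant neighbourhood of its fixed point. Their regular levels are tori, all with the same frequencies. This can be achieved by a $C^\infty$ change of the table which is arbitrarily small in $C^3$ and supported arbitrarily close to $O$.*

*Proof.* The planes spanned by $v_j,\sigma v_j$ are real and mutually skew-orthogonal. Up to constant factors, the functions $z_jw_j$ are positive definite $\Lambda$-invariant forms on them. They give the integrals, and also arbitrarily small invariant neighbourhoods. Cutting off $\tilde f-f=O_4$ at distance $\varepsilon$ from $O$ changes the table by $O(\varepsilon)$ in $C^3$. $\Box$

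**A scalar equation.** The following construction does not need an orthogonal reflection. For a symplectic map $K$ close to the identity, write
$$K=(q,p),\qquad K'=J^{-1}\circ K\circ\Lambda=(q',p').$$
From now on $q,p,q',p'$, and also $W$ and $\xi$, are functions on the source of $K$. Since $K'$ is close to $M_g$ and the mirror is non-degenerate, $(p,p')$ are local coordinates.

As $K'$ is antisymplectic, the form $q\cdot dp+q'\cdot dp'$ is closed. Define
$$E(K,g)=\int(q\cdot dp+q'\cdot dp')-Wg(\xi),\tag{3.2}$$
with the constant of integration chosen so that $E$ vanishes at $0$. For a function $h$, define the vector field $Y_h$ by $\omega(Y_h,\cdot)=dh$.

**Lemma 3.3.**

*(a) If $E(K,g)=0$, then $T\circ K=K\circ\Lambda$.*

*(b) Under variations $\dot K=DK\cdot Y_h$ and $\dot g$, we have, up to a constant,*
$$\dot E=h-h\circ\Lambda-W\dot g(\xi)+dE(Z),\tag{3.3}$$
*where $Z$ is the vector field with components $(\dot p,\dot p')$ in the coordinates $(p,p')$.*

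*Proof.* We have
$$dE=(q-\partial_pS)\cdot dp+(q'-\partial_{p'}S)\cdot dp'.\tag{3.4}$$
If $E=0$, then (2.2) gives $M_g\circ K=K'$, which proves (a).

For (b), note that $\dot K'=DK'\cdot Y_{h\circ\Lambda}$. By Cartan's formula, the variation of $q\cdot dp$ is $d(q\cdot\dot p+h)$. That of $q'\cdot dp'$ is $d(q'\cdot\dot p'-h\circ\Lambda)$. Subtract the variation of $S(p,p')$ and use (3.4). $\Box$

**Scaling.** Replace $K$, $J$, $g$ and $W(p,p')$ by
$$\varepsilon^{-1}K(\varepsilon\,\cdot),\qquad \varepsilon^{-1}J(\varepsilon\,\cdot),\qquad \varepsilon^{-2}g(\varepsilon\,\cdot),\qquad W(\varepsilon p,\varepsilon p').\tag{3.5}$$
The formulas for $\xi$ and $S$, as well as (2.2) and (3.2), keep their form. The function $E$ becomes $\varepsilon^{-2}E(\varepsilon\,\cdot)$.

## 4. The averaging operator

Denote by $\langle h\rangle$ the mean of $h(u,y)$ over the rotations of the $n$ planes $(u_j,y_j)$. This operation retains exactly the monomials $z^kw^k=s^k$, where $s_j=u_j^2+y_j^2$. These are the terms which $h-h\circ\Lambda$ cannot produce, so in (3.3) they must be removed by changing the mirror.

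Call a series in $u$ *fully even* if it is even in each $u_j$. We have $\langle u^{2k}\rangle=c_ks^k$, where $c_k>0$ is a product of moments of the Chebyshev weight. Thus averaging is a bijection from fully even series to series in $s$. We need a perturbed version of this fact, with estimates.

Let $B_R\subset\mathbf C^{2n}$ be the Hermitian ball $|u|^2+|y|^2<R^2$, and let $b_R\subset\mathbf C^n$ be the ball $|u|<R$. Denote by $|h|_R$ the supremum norm on $B_R$, and by $|h|_{R,m}$ the $C^m$ norm. Fix $m=2n+3$.

In this section, $\frac12\le R\le1$, and constants depend only on $n$. We consider holomorphic maps $\xi:B_R\to\mathbf C^n$ and $W:B_R\to\mathbf C$ such that
$$\xi(u,-y)=\xi(u,y),\qquad \xi=u+O_2,\qquad W(0)=2,\tag{4.1}$$
$$|\xi-u|_{R,m}\le\eta,\qquad |W-2|_{R,m}\le\eta,\tag{4.2}$$
where $\eta=\eta(n)>0$ is sufficiently small. Put $X(u)=\xi(u,0)$.

**Lemma 4.1.** *The map $X$ is injective on $b_R$. For each $u\in b_R$, the set $X(b_R)$ contains the open ball of radius $(R-|u|)/2$ about $X(u)$. Moreover,*
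$$\xi(B_R)=X(b_R).$$

*Proof.* The map $X-\mathrm{id}$ has Lipschitz constant at most $1/2$. This gives injectivity and, by the contraction principle, the second statement. By (4.1), $\partial_y\xi(u,0)=0$. Hence, on $B_R$,
$$|\xi(u,y)-X(u)|\le\tfrac14|y|^2<\tfrac14(R^2-|u|^2)\le\tfrac12(R-|u|).\qquad\Box$$

Consequently, $\psi=X^{-1}\circ\xi$ maps $B_R$ into $b_R$, with the same radius $R$.

**Proposition 4.2.** *Let $N\ge3$, and let $E=O_N$ be holomorphic and bounded on $B_R$. There is a unique fully even polynomial $\varphi(u)$ of degree less than $2N-2$ such that*
$$\langle W\,\varphi\circ\psi-E\rangle=O_{2N-2}.\tag{4.3}$$
*It satisfies $\varphi=O_N$ and*
$$|\varphi|_R\le CN^{4n}|E|_R.\tag{4.4}$$

*Proof.* Since $\psi=u+O_2$, the operator
$$\mathcal A\varphi=\tfrac12\langle W\,\varphi\circ\psi\rangle$$
is triangular with respect to degree. Its diagonal part is the bijection $\mathcal A_0\varphi=\langle\varphi\rangle$. This gives existence, uniqueness and $\varphi=O_N$. So far only (4.1) was used, so these statements also hold for germs. We prove the estimate in four steps.

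*Step 1: a norm.* For a power series $h(u,y)$, let $\hat h$ be the series whose coefficients are the absolute values of those of $h$. Let $P$ be the set of real points of $B_R$ with all coordinates positive. Put
$$\|h\|=\int_P\hat h\,du\,dy .$$
This is a weighted $\ell^1$ norm on the coefficients, so truncation does not increase it.

A monomial in $u,y$ with some odd exponent has mean zero. A monomial with all exponents even has mean $cs^k$ with $c>0$, and $s^k$ has positive coefficients and even exponents. The norms of this monomial and of its mean are both $4^{-n}$ times their integrals over the real ball. They are equal by rotation invariance. Hence $\|\langle h\rangle\|\le\|h\|$.

Different powers $s^k$ have no monomials in common. Therefore $\mathcal A_0$ is an isometry from the Banach space of fully even series of finite norm onto that of series in $s$.

*Step 2: majorants.* By Cauchy's inequalities, every term of the Taylor series of $h$ is bounded on $B_R$ by $|h|_R$. Apply this after acting $2n+1$ times with the Euler operator. Each term of degree $k\geq1$ is then bounded by $Ck^{-2n-1}|h|_{R,2n+1}$. There are at most $(k+1)^{2n-1}$ such terms, so
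$$\sup_P\hat h\le C|h|_{R,2n+1}.\tag{4.5}$$

Write $\psi=u+\rho$. The chain rule gives $|\rho|_{R,m}\le C\eta$. Also, $\rho$ has no terms of degree less than $2$ in $y$. Apply (4.5) to $W-2$ and to the first and second derivatives of $\rho$. On $P$ we obtain
$$|\hat\rho|\le\kappa|y|^2,\qquad |\partial_u\hat\rho|\le\kappa,\qquad \tfrac12\hat W\le1+\kappa,\qquad\text{with }\kappa=C\eta.\tag{4.6}$$

*Step 3: a change of variables.* Consider the map
$$(u,y)\mapsto\bigl(u+\hat\rho(u,y),\ \sqrt{1-3\kappa}\;y\bigr).$$
By (4.6), $|u+\hat\rho|^2\le|u|^2+3\kappa|y|^2$, so it sends $P$ into $P$. It is injective, since the slices $y=\mathrm{const}$ of $P$ are convex and $\kappa<1$. Its Jacobian is at least $(1-\kappa)^n(1-3\kappa)^{n/2}$. As $\varphi$ does not depend on $y$, we get
$$\int_P\hat\varphi(u+\hat\rho)\,du\,dy\le(1-\kappa)^{-n}(1-3\kappa)^{-n/2}\|\varphi\|.$$

The series $\frac12W\varphi(u+\rho)-\varphi(u)$ is majorized coefficientwise by $\frac12\hat W\hat\varphi(u+\hat\rho)-\hat\varphi(u)$. Thus, for small $\eta$ and every fully even $\varphi$ of finite norm,
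$$\|(\mathcal A-\mathcal A_0)\varphi\|\le\left(\frac{1+\kappa}{(1-\kappa)^{n}(1-3\kappa)^{n/2}}-1\right)\|\varphi\|\le\tfrac12\|\varphi\|.$$
Hence $\mathcal A$ is invertible and $\|\mathcal A^{-1}\|\le2$.

*Step 4: supremum norms.* Let $E^*$ be the part of $E$ of degree less than $2N-2$. By triangularity, the solution of (4.3) is a truncation of $\frac12\mathcal A^{-1}\langle E^*\rangle$. Counting monomials, we find
$$\|\varphi\|\le\|E^*\|\le CN^{2n}|E|_R .$$

Let $\hat\varphi$ attain its maximum over $\overline P$ at a point $v$. This maximum is at least $|\varphi|_R$. The cube
$$(1-1/N)v+\bigl[0,R/(N\sqrt{2n})\bigr]^{2n}$$
lies in $\overline P$, and on it $\hat\varphi\ge(1-1/N)^{2N}\hat\varphi(v)\ge\hat\varphi(v)/16$. Therefore $|\varphi|_R\le CN^{2n}\|\varphi\|$, which gives (4.4). $\Box$

## 5. Proof of the linearization theorem

We first construct a sequence of germs $(K_j,g_j)$, and then bound it on a fixed neighbourhood of the origin.

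### 5.1 The iteration

The maps $K_j$ will be real-analytic, symplectic, tangent to the identity, and such that
$$J\circ K_j=K_j\circ\tau.\tag{5.1}$$
For such a map, $K'=K\circ\sigma$. Hence $\xi$, $W$ and $E$ are invariant under $\sigma$, and their definitions no longer involve $J$.

By (3.1), the linear part of $\xi$ is $-f''(0)q$. It is invertible on the fixed space $\{y=0\}$ of $\sigma$. We choose complex linear coordinates in the $\xi$-space in which this linear part is $u$. Then (4.1) holds.

**The initial pair.** Take $g_0=g$. The map $\frac12(\mathrm{id}+\tau\circ J)$ is tangent to the identity and conjugates $J$ to $\tau$. It carries $\omega$ to a form which equals $\omega$ at $0$ and changes sign under $\tau$. Moser's proof of the Darboux theorem, with the radial primitive, restores $\omega$ by a map tangent to the identity and commuting with $\tau$. This gives $K_0$.

Since $M_g\circ K_0$ and $K_0\circ\sigma$ have the same linear part, (3.4) gives $E(K_0,g_0)=O_3$.

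**The step.** Suppose that $E=E(K,g)=O_N$, with $N\ge3$. Let $\varphi$ solve (4.3). Let
$$G=\sum G_{kl}z^kw^l$$
be the part of $W\varphi\circ\psi-E$ of degree less than $2N-2$. Then $G=O_N$, $\langle G\rangle=0$ and $G\circ\sigma=G$. Put
$$h=\sum_{k\ne l}\frac{G_{kl}}{1-\lambda^{k-l}}\,z^kw^l.\tag{5.2}$$
This is the unique solution of $h-h\circ\Lambda=G$ with mean zero. Denote by $\Phi_t$ the flow of $Y_h$, and set
$$K_+=K\circ\Phi_1,\qquad g_+=g+\varphi\circ X^{-1}.\tag{5.3}$$

**Lemma 5.1.** *The pair $(K_+,g_+)$ is real, $K_+$ satisfies (5.1), and $E(K_+,g_+)=O_{2N-2}$.*

*Proof.* Complex conjugation commutes with $\sigma$ and $\Lambda$. It therefore permutes the coordinate axes of the $u$-space, and preserves the class of fully even polynomials. It also commutes with averaging, which is the spectral projection onto $\Lambda$-invariant series. By uniqueness, $\varphi$ and $h$ are real, and so is (5.3).

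The polynomial $h^*=-h\circ\tau$ has mean zero, and
$$h^*-h^*\circ\Lambda=(h-h\circ\Lambda)\circ\sigma=G.$$
Hence $h\circ\tau=-h$. Since $\tau$ is antisymplectic, it commutes with $\Phi_t$, and (5.1) is preserved.

Put $E_t=E(K\circ\Phi_t,g)$. By (3.3),
$$\dot E_t=G+dE_t(Z_t),\qquad Z_t=O_{N-1}.$$
Differentiation along $Z_t$ raises the order by at least $N-2\ge1$. Induction on the degree gives $E_t=O_N$, and then $E_1=E+G+O_{2N-2}$.

Passing from $K$ to $K_+$ changes $\xi$ and $W$ by $O_{N-1}$, while $g_+-g=O_N$. Therefore
$$E(K_+,g_+)=E+G-W\varphi\circ\psi+O_{2N-2}=O_{2N-2}.\qquad\Box$$

We obtain pairs $(K_j,g_j)$ with
$$E(K_j,g_j)=O_{N_j},\qquad N_j=2^j+2.$$
Each of their Taylor coefficients is eventually constant. Denote the formal limit by $(K_\infty,g_\infty)$. It satisfies $E=0$. Every $\varphi$ is even and of order at least $3$, so $g_\infty=g+O_4$. The construction commutes with the scaling (3.5).

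### 5.2 Convergence

Fix $\beta>0$ such that, for all sufficiently small $\varepsilon$ in (3.5) and all $R\in[\frac12,1]$, the bound $|K-\mathrm{id}|_{R,m}\le\beta$ implies (4.2). Below, $C$ denotes constants independent of $j$, $j_0$ and $\varepsilon$. Put
$$a=6n+m+3,\qquad \delta_j=\frac{\log\bigl(N_j^{a}\,\Omega(2N_j)\bigr)}{N_j}\ \ge\ \frac1{N_j}.$$
The Bruno condition gives $\sum\delta_j<\infty$. Take $j_0$ large, with $4\sum_{j\ge j_0}\delta_j<\log2$. Define
$$R_{j_0}=1,\qquad R_{j+1}=e^{-4\delta_j}R_j,$$
so that all $R_j>\frac12$.

Let $g^{(2)}$ be the quadratic part of $g$. We claim that, after scaling, the following hold for all $j\ge j_0$:

1. $K_j$ is holomorphic on $B_{R_j}$, and $|K_j-\mathrm{id}|_{R_j,m}\le\beta(1-1/N_j)$.
2. $g_j$ is holomorphic on $U_j=X_j(b_{R_j})$, and $|g_j-g^{(2)}|\le1-1/N_j$ there.

Once $j_0$ is fixed, both hold for $j=j_0$ if $\varepsilon$ is small enough. Assume them for some $j$. Write $N=N_j$ and $r_k=e^{-k\delta_j}R_j$ for $1\le k\le4$. Consecutive radii $r_k$ differ by at least $1/(2N)$.

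By Lemma 4.1, $\xi_j(B_{R_j})=U_j$. Hence $E=E(K_j,g_j)$ is holomorphic on the whole ball $B_{R_j}$, and $|E|_{R_j}\le C$. Since $E=O_N$, the Schwarz lemma gives
$$|E|_{r_1}\le Ce^{-N\delta_j}=CN^{-a}\,\Omega(2N)^{-1}.$$
Apply Proposition 4.2 on $B_{r_1}$. This set is also a ball in the coordinates $(z,w)$, so Cauchy's inequalities apply to the terms of (5.2). We get
$$|\varphi|_{r_1}+|h|_{r_1}\le CN^{6n-a}=CN^{-m-3}.$$

It follows that $|Y_h|_{r_2}\le CN^{-m-2}$. For large $j_0$, the maps $\Phi_t$, $0\le t\le1$, therefore send $B_{r_3}$ into $B_{r_2}$, and
$$|K_{j+1}-K_j|_{r_3}\le CN^{-m-2},\qquad |K_{j+1}-K_j|_{r_4,m}\le CN^{-2}.$$
As $1/N_j-1/N_{j+1}\ge1/(4N)$, the first claim follows for $j+1$, provided $j_0$ is large.

For $u\in b_{r_4}$, we have
$$|X_{j+1}(u)-X_j(u)|\le CN^{-2}<\tfrac12(r_1-|u|).$$
By Lemma 4.1, $U_{j+1}\subset X_j(b_{r_1})$. On this set, $g_{j+1}-g_j=\varphi\circ X_j^{-1}$ is holomorphic and bounded by $CN^{-2}$. The second claim follows.

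Thus the maps $K_j$ are uniformly bounded on $B_{1/2}$. The functions $g_j$ are uniformly bounded on $b_{1/4}$, which lies in every $U_j$ by Lemma 4.1. Hence $K_\infty$ and $g_\infty$ converge.

Let $\tilde f$ be the mirror with Legendre transform $g_\infty$. Then $\tilde f=f+O_4$, and by Lemma 3.3(a), $K_\infty$ linearizes its return map. Theorem 3.1 is proved. $\Box$

**Remark 5.2.** The corrections of the mirror are even in the coordinate $X_j^{-1}(\xi)$, which changes at each step. In particular, the odd Taylor coefficients of $\tilde f$ of degree greater than $3$ are not prescribed, in contrast to [Kov2025].

## 6. Symmetric tables and Treschev's conjecture

Fix $\ell>0$ and consider the table
$$-2\ell-f(x)<x_0<f(x),$$
where $f$ is even in each $x_j$. The $x_0$-axis carries a 2-periodic trajectory. Let $T$ be the billiard map followed by the symmetry which exchanges the two mirrors.

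In the Euclidean case with $|\lambda_j|=1$, the formal part of the next theorem is due to Treschev [Tre2013, Tre2017], and the convergence is his conjecture.

**Theorem 6.1.** *Let $\lambda_1,\dots,\lambda_n$ satisfy the Bruno condition, and let the numbers $\mu_j=2-\lambda_j-\lambda_j^{-1}$ be real. There is exactly one formal series*
$$f(x)=-\frac1{8\ell}\sum_{j=1}^n\nu_j\mu_jx_j^2+O_4,\tag{6.1}$$
*even in each variable, for which $T$ is formally linearizable. This series converges, and $T$ is analytically and symplectically conjugate to its linear part, whose eigenvalues are $\lambda_j^{\pm1}$.*

*Proof.* The map $T$ is the return map of the billiard between the mirror $x_0=f(x)$ and the flat mirror $x_0=-\ell$. For this billiard,
$$J(q,p)=(q+2\ell\nabla\gamma(p),-p).$$
By (3.1), $\Lambda$ preserves each plane $(q_j,p_j)$ and has trace $2-\mu_j$ there. Since $\mu_j\ne0$, the mirror is non-degenerate.

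Apply the construction of Section 5 to the quadratic part of (6.1), starting from
$$K_0(q,p)=\bigl(q-\ell\,\nabla(\gamma-\gamma^{(2)})(p),\ p\bigr),$$
where $\gamma^{(2)}$ is the quadratic part of $\gamma$. This map satisfies (5.1). The initial data and every step commute with the sign changes $(q_j,p_j)\mapsto(-q_j,-p_j)$. Hence the resulting analytic mirror is even in each variable.

Suppose that there is a second formal solution. Let $\Delta\neq0$ be the lowest homogeneous part of the difference of the two Legendre transforms. In coordinates linearizing the first return map, the second is $\Lambda\circ(\mathrm{id}\pm Y_{2\Delta(\xi)}+\dots)$. To first order, $\xi_j$ is a non-zero multiple of $u_j$. Since $\Delta$ is fully even, the leading part of $\Delta(\xi)$ has non-zero mean. Thus the second map has a non-zero resonant term in its normal form, and is not linearizable. $\Box$

**Example 6.2.** Let $n=1$ and $f=f_2x^2+f_4x^4+\dots$. The first Birkhoff invariant is proportional to the mean of the quartic part of the chord length
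$$\bigl((2\ell+f(x)+f(x'))^2+\nu(x-x')^2\bigr)^{1/2}$$
over $x=\cos\theta$, $x'=\cos(\theta+\alpha)$, where $\lambda=e^{i\alpha}$. This mean is $\frac34f_4+\mu^2(\mu-1)/(512\ell^3)$. Therefore
$$f(x)=-\frac{\nu\mu}{8\ell}\,x^2+\frac{\mu^2(1-\mu)}{384\,\ell^3}\,x^4+\dots$$
The central conic with the same vertices and curvature has $f_4=-\mu^2/(128\ell^3)$. The two values agree only at the resonances $\lambda=\pm1$. So the two mirrors of Theorem 6.1 never lie on one conic.

**Example 6.3.** In the Minkowski plane, consider the $\mathsf x$-axis of the ellipse $\mathsf x^2/a+\mathsf y^2/b=1$ studied in [ADR2019]. Here $\ell=\sqrt a$, $\nu=-1$ and $\lambda+\lambda^{-1}=2+4a/b$. The Bruno condition holds for all $a,b>0$. The linearizable analytic table with the same vertices and curvature is
$$\pm\mathsf x=\sqrt a\left(1-\frac{\mathsf y^2}{2b}+\frac{4a+b}{24\,b^3}\,\mathsf y^4+\dots\right).$$

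## 7. Density of locally integrable tables in the Euclidean plane

In this section, a *table* is a closed convex $C^\infty$ curve of positive curvature in the Euclidean plane. Orthogonal reflections are no longer required.

**Theorem 7.1.** *Every table is a $C^\infty$ limit of tables whose phase space contains a periodic open disc on which the return map is smoothly conjugate to a Diophantine rotation.*

We use two published results.

* **Rational caustics** [KZ2018]. Every analytic table can be approximated, with all derivatives, by tables having a caustic of some rotation number $1/k$ whose tangent trajectories are all $k$-periodic. Such tables are therefore $C^\infty$-dense.
* **The Nash–Moser theorem with quadratic error** [Ham1982, Part III, Theorem 3.3.1]. Let $\mathcal E(v,\varepsilon)$ be a smooth tame map of tame Fréchet spaces, defined near $(0,0)$, with $\mathcal E(0,0)=0$. Suppose that there are smooth tame families $V(v,\varepsilon)$ of linear maps and $Q(v,\varepsilon)$ of bilinear maps such that $D_v\mathcal E\cdot VH=H+Q\{\mathcal E,H\}$ for all $H$. Then $\mathcal E(v,\varepsilon)=0$ has a solution $v(\varepsilon)$ depending smoothly on small $\varepsilon$.

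**Proposition 7.2.** *Let an elliptic periodic trajectory with Diophantine multiplier meet a point $O$ once per period. Suppose that $K_0^{-1}\circ T\circ K_0=\Lambda+O_{N+1}$, where $N\ge3$ and $K_0$ is a symplectic germ tangent to the identity. Then a $C^\infty$ change of the table near $O$, arbitrarily small in $C^N$, makes the return map smoothly conjugate to $\Lambda$ on an invariant disc.*

*Proof.* Choose real linear coordinates $(u,y)$ in which $\Lambda$ is a rotation and the linear part of $\xi$ is $u$. Let $D_r$ be the closed real disc of radius $r$. Apply the scaling (3.5); the scaled data are smooth in $\varepsilon$, including at $\varepsilon=0$.

A small $F\in C^\infty(D_3)$ is the generating function of an area-preserving map $\Phi_F$ close to the identity on $D_2$. For $v=(F,\varphi)$ with $\varphi\in C^\infty[-3,3]$, put
$$\mathcal E(v,\varepsilon)=E(K_0\circ\Phi_F,\ g+\varphi)\in C^\infty(D_1)/\mathbf R .$$
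This map is smooth and tame. By (3.4), $\mathcal E(0,\varepsilon)=O(\varepsilon^N)$.

Up to a constant factor, the Hamiltonian $h$ of a variation $\dot F$ is $\dot F$ composed with a map close to the identity. Using a linear extension operator, we can thus realize any $h\in C^\infty(D_1)$ by a tame choice of $\dot F$. The last term of (3.3) is a quadratic error. To construct $V$, it remains to solve
$$h-h\circ\Lambda-W\dot\varphi(\xi)=H\quad\text{on }D_1$$
smoothly and tamely. Since $\lambda$ is Diophantine, Fourier expansion in the angle gives $h$ with a fixed loss of derivatives, as soon as
$$\langle W\dot\varphi(\xi)\rangle=-\langle H\rangle.\tag{7.1}$$

*Reduction of (7.1).* The function $\xi$ is close to $u$, so $(\xi,y)$ are coordinates. On each line $\xi=\mathrm{const}$, the function $s=u^2+y^2$ has a non-degenerate minimum $s_0(\xi)$. In turn, $s_0$ has a non-degenerate minimum equal to $0$. Taylor's formula and square roots give
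$$s_0=\tilde u(\xi)^2,\qquad s-s_0=\tilde y^2.$$
The map $\Psi=(\tilde u,\tilde y)$ is close to the identity, preserves $s$, and depends smoothly and tamely on the data.

We look for $\dot\varphi=\chi\circ\tilde u$ with $\chi$ even. Change variables by $\Psi$ in the integrals over $D_r$ and differentiate in $r$. Equation (7.1) becomes
$$\langle A\,\chi(u)\rangle=-\langle H\rangle,\qquad A=(W\circ\Psi^{-1})\det D\Psi^{-1}.\tag{7.2}$$
The function $A$ is close to a non-zero constant $A_0$.

*Solution of (7.2).* Let $\mathcal SH(r)$ be the mean of $H(re_1,re_2)$ over the unit sphere $e\in S^2$. Then $\mathcal SH=\mathcal S\langle H\rangle$. On rotation-invariant functions, $r\mathcal S$ is the classical Abel transform, which is injective. So (7.2) is equivalent to $(r\mathcal S(A\chi))'=-(r\mathcal SH)'$.

By Archimedes' formula,
$$r\,\mathcal S(A\chi)(r)=\frac1{4\pi}\int_{-r}^r\chi(t)\int_0^{2\pi}A\bigl(t,\sqrt{r^2-t^2}\cos\theta\bigr)\,d\theta\,dt.$$
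Differentiating in $r$ and integrating by parts in $\theta$, we get the operator
$$\mathcal L\chi(r)=\frac{A(r,0)+A(-r,0)}2\,\chi(r)+\frac{r^2}{4\pi}\int_{-1}^1\!\int_0^{2\pi}\chi(rt)\,A_{yy}\bigl(rt,r\sqrt{1-t^2}\cos\theta\bigr)\sin^2\theta\,d\theta\,dt$$
on even functions on $[-1,1]$.

For $A$ in a small $C^3$ neighbourhood of $A_0$, we have $\|\mathcal L-A_0\|\le|A_0|/2$ on $C^0$. On the same neighbourhood, the Leibniz rule and interpolation give, for every $k\geq1$,
$$\|(\mathcal L\chi-A_0\chi)^{(k)}\|_{C^0}\le\tfrac12|A_0|\,\|\chi^{(k)}\|_{C^0}+C_k\bigl(\|\chi\|_{C^{k-1}}+\|A\|_{C^{k+2}}\|\chi\|_{C^0}\bigr).$$
Hence $\mathcal L$ is invertible on every $C^k$, with tame estimates. Its inverse is then a smooth tame family [Ham1982, Part II, Theorem 3.1.1]. Take $\chi=-\mathcal L^{-1}(r\mathcal SH)'$ and extend it linearly, with support slightly larger than $[-1,1]$. This completes the construction of $V$ and $Q$.

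*Size of the perturbation.* The map
$$\varepsilon^{1-N}\mathcal E(\varepsilon^{N-1}v,\varepsilon)$$
extends smoothly and tamely to $\varepsilon=0$ by Taylor's formula. It vanishes at $(0,0)$ and inherits a right inverse with quadratic error. The Nash–Moser theorem gives zeros $(F_\varepsilon,\varphi_\varepsilon)$ of this map, bounded in every $C^k$ as $\varepsilon\to0$.

Cut off $\varphi_\varepsilon$ outside $[-2,2]$ and undo the scaling. The function $g$ changes by $\varepsilon^{N+1}\varphi_\varepsilon(\xi/\varepsilon)$, which is $O(\varepsilon)$ in $C^N$. Lemma 3.3(a) gives the conjugacy. $\Box$

*Proof of Theorem 7.1.* Fix $N=2l-1\ge3$. We may assume that the table has a caustic of $k$-periodic trajectories with rotation number $1/k$. Choose one of them and one of its $k$ distinct reflection points $O$.

Orbits on an invariant graph have no conjugate points. Hence the equation stating that the $k$-th impact point equals the initial one defines a smooth curve, which is the curve of fixed points of $T$. Choose area-preserving coordinates $(x,\zeta)$ in which $x$ is the value of $\xi$ at the impact point and this curve is $\zeta=0$. Then
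$$T(x,\zeta)=\bigl(x+a(x)\zeta+O(\zeta^2),\ \zeta+O(\zeta^2)\bigr),\qquad a(0)\ne0.$$

Replace $g$ by $g+t^2U$, where $U=U_1\xi^2+\dots+U_l\xi^{2l}$, with a fixed cut-off near $O$. The chosen trajectory persists. By (2.1), the first-order change of $T$ is generated by the Hamiltonian $\pm t^2WU(\xi)$. After the substitution $\zeta=tY$, the return map is smooth in $t$ and equals the identity at $t=0$. Its $t$-derivative there is the Hamiltonian vector field of
$$H_0=\tfrac12a(x)Y^2+c(x)U(x),\qquad c(0)\ne0.$$
Fix $U_1$ so that $a(0)c(0)U_1>0$.

The $N$-jets at $0$ of area-preserving maps fixing $0$ form a Lie group. For small $t$, the jet of the return map is therefore that of the time-$t$ map of a polynomial Hamiltonian $H_t$, which depends smoothly on $(t,U)$. The Birkhoff normal form of $H_t$ up to degree $2l$ is
$$\beta_1I+\beta_2I^2+\dots+\beta_lI^l,\qquad\beta_1\ne0,$$
where $I$ is the action and the $\beta_i$ are smooth in $(t,U)$.

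At $t=0$ and for $i\ge2$, the coefficient $\beta_i$ is a non-zero multiple of $U_i$ plus a function of $U_1,\dots,U_{i-1}$, because $x^{2i}$ has non-zero mean. By the implicit function theorem, there are bounded $U_2(t),\dots,U_l(t)$ for which $\beta_2=\dots=\beta_l=0$.

The multipliers are $e^{\pm it\beta_1}$, and they are Diophantine for arbitrarily small $t\neq0$. For such $t$, the table is $C^\infty$-close to the given one and satisfies the assumptions of Proposition 7.2. Since $N$ is arbitrarily large, the theorem follows. $\Box$

**Remark 7.3.** The mirrors of Theorems 3.1 and 6.1 are analytic germs, while the closed tables of Corollary 3.2 and Theorem 7.1 are only $C^\infty$. We do not know whether a closed real-analytic convex table can have a linearizable elliptic trajectory. Nor do we prove that the Bruno condition is necessary.
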